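\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Hm{\mathcal H^m}
\def\M{\mathbf M}
\def\e{\epsilon}
\def\bs{\setminus}
\def\res{\mathbin{\llcorner}}
\def\cB{\overline B}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{defn}[equation]{Definition}

\begin{document}

\centerline{\Large\textbf{Persistent singularities for minimizers}}
\smallskip
\centerline{\Large\textbf{of generic elliptic integrands}}

\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large\textbf{Abstract.}}

\bigskip

We prove that generic regularity fails for generic anisotropic Plateau problems of dimension $m$ and codimension $k$, whenever $2\le k\le m$. For an open dense set of integrands, and for an open dense set of smooth norms, there is an open set of smooth boundaries whose unique minimizer has a singular set of dimension $m-k$. This includes surfaces in four dimensions, where area minimizers are generically smooth. The proof rests on an approximation of integral currents by several transverse Lipschitz graphs, with an error that is linear in the excess.

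\bigskip

\section{Introduction}

We study integral currents that minimize an anisotropic area in codimension at least two, and ask whether their singularities can be removed by a small change of the data.

For the usual area this is a classical question. White asked it for homology classes and perturbations of the Riemannian metric (\cite{Br}, Problem 5.16). The answer is yes for hypersurfaces of low dimension, see \cite{HS,Sm,CMS}. It is also yes for two-dimensional surfaces in every codimension \cite{Wh,Moo}. On the other hand, when the dimension and the codimension are both at least three, Liu \cite{Liu1} proved that orthogonal transverse self-intersections can persist on open sets of metrics. He conjectures that area-minimizing integral currents of codimension two are generically smooth. See \cite{Liu2,CLW} for persistent singularities of minimizers modulo 2 and of stationary submanifolds.

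Here we consider the same question for the functionals introduced by Almgren \cite{Al}; a recent survey is \cite{DR}. Fix integers $m,k\ge2$, set $n=m+k$, and let $G$ be the manifold of unit simple $m$-vectors of $\R^n$, that is, of oriented $m$-planes.

\begin{defn}[integrands and minimizers]
An integrand is a smooth function $H:\R^n\times G\to(0,\infty)$, extended by $H(z,t\xi)=tH(z,\xi)$ for $t>0$. It is called constant if it does not depend on $z$. For a compactly supported integral $m$-current $T$ we set
\begin{equation}
H(T)=\int H(z,\vec T(z))\,d\|T\|(z).
\end{equation}
We say that $T$ is $H$-minimizing if $H(T)\le H(T')$ for all such currents $T'$ with $\partial T'=\partial T$. A point of $\operatorname{spt}T\bs\operatorname{spt}\partial T$ is singular if $\operatorname{spt}T$ is not a smooth embedded submanifold near it.
\end{defn}

The area corresponds to $H=1$. A constant integrand $F$ is elliptic if $F(T)-F(D)\ge c(\M(T)-\M(D))$ for some $c>0$, whenever $D$ is a flat disc and $\partial T=\partial D$. This is an open condition in $C^2(G)$. Every smooth norm on $\R^n$ also gives a constant integrand, the Busemann--Hausdorff integrand, for which $F(T)$ is the Hausdorff measure of $T$ in that norm, counted with multiplicity.

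The weakest form of generic regularity that one could hope for is the following property of $F$:
\begin{equation}\label{GR}
\begin{split}
&\text{for a dense set of smooth closed oriented $(m-1)$-submanifolds $\Gamma$,}\\
&\text{some $F$-minimizing current bounded by $\Gamma$ has no singular point.}
\end{split}
\end{equation}
We will show that when $k\le m$, the property \eqref{GR} fails for an open dense set of integrands. The singularities responsible for this are modelled on the following unions of planes.

\begin{defn}[exposed transverse families]\label{exposed}
Let $Q\ge2$, let $\xi_1,\dots,\xi_Q\in G$, and denote by $P_1,\dots,P_Q$ the corresponding planes. The family is transverse if the sum $P_1^\perp+\dots+P_Q^\perp$ is direct. It is exposed for a constant integrand $F$ if there are a constant $m$-form $\omega$ and a number $a>0$ such that $F(\xi_i)=\omega(\xi_i)$ for all $i$, and
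\begin{equation}\label{gap}
F(\xi)-\omega(\xi)\ge a\,d(\xi)^2\ \text{ for }\xi\in G,\qquad\text{where }d(\xi)=\min_i|\xi-\xi_i|.
\end{equation}
\end{defn}

For example, take $\R^4=\C^2$ and $F=1+tq$, where $t>0$ is small and $q\ge0$ is a smooth function comparable to the squared distance to the two complex axes. By Wirtinger's inequality these axes form an exposed family, with $\omega$ the K\"ahler form.

Given a transverse family, we orient the disc $D_i=P_i\cap B(0,i)$ by $\xi_i$, and we set $\Gamma=\partial D_1\cup\dots\cup\partial D_Q$. The radii are distinct, so $\Gamma$ is a smooth embedded submanifold. Our first result describes the minimizers for all nearby data.

\begin{thm}\label{main}
Let $F$ be a constant integrand with an exposed transverse family $\xi_1,\dots,\xi_Q$. Then there is $\delta>0$ with the following property. Let $H$ be an integrand and $\gamma:\Gamma\to\R^n$ a smooth map, such that
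\begin{equation}
\|H-F\|_{C^6}\le\delta\quad\text{and}\quad\|\gamma-\mathrm{id}\|_{C^7}\le\delta .
\end{equation}
Then there is exactly one $H$-minimizing current with boundary $\gamma_\#\cur\Gamma$. It is the sum of $Q$ smooth embedded discs $\Sigma_i\subset B(0,Q+1)$, and there is a diffeomorphism of $\R^n$ that maps each $\Sigma_i$ onto a convex neighborhood of $0$ in $P_i$.

In particular the singular set of the minimizer is nonempty, has dimension $m-k$, and contains a point where all $Q$ sheets cross.
\end{thm}

The hypothesis looks special, but it holds after an arbitrarily small change of any integrand. This gives the result announced in the title. All spaces below carry the $C^\infty$ topology. By a smooth norm we mean a norm whose unit sphere is smooth and has positive curvature, and we identify it with its Busemann--Hausdorff integrand when we speak of minimizers.

\begin{thm}\label{generic}
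Let $2\le k\le m$ and $Q=\lfloor n/k\rfloor$. Let $\mathcal F$ be the space of all constant integrands, or of the even ones, or of the elliptic ones, or of the smooth norms on $\R^n$. Then there is an open dense set $\mathcal U\subset\mathcal F$ such that for each $F\in\mathcal U$ the conclusion of Theorem \ref{main} holds, for some transverse family of $Q$ planes and some $\delta>0$.

Thus \eqref{GR} fails for every $F\in\mathcal U$, and the singularities remain even if we also perturb the integrand in a way that depends on the position.
\end{thm}

In codimension two, for instance, every normal crossing $z_1\cdots z_Q=0$ with $2Q\le n$ occurs as a stable singularity for a generic integrand. As far as we know, Theorem \ref{generic} is new in its whole range, and in codimension two no integrand was known for which \eqref{GR} fails.

The same phenomenon occurs for homology classes, arbitrarily near the area. So the generic regularity theorem for surfaces in \cite{Wh} does not extend to elliptic integrands.

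\begin{thm}\label{nodal}
Let $N$ be a compact K\"ahler surface, and let $\Sigma\subset N$ be an irreducible complex curve whose singularities are $\nu\ge1$ ordinary double points. There is an open set $\mathcal V$ of elliptic integrands on $N$, with the area in its closure, such that for $H\in\mathcal V$ every cycle that minimizes $H$ in the integral homology class of $\Sigma$ is a smooth immersed surface with exactly $\nu$ transverse double points.
\end{thm}

We make no claim for $k=1$ or $k>m$. Nor do we decide Liu's conjecture for the area in codimension two. For the area, two complex lines in $\C^2$ are calibrated but not exposed, and the curves $z_1z_2=\e$ show that their crossing does not persist.

\medskip

Let us describe the difficulty and the plan of the proof. At $H=F$, $\gamma=\mathrm{id}$, the form $\omega$ calibrates the union of the $D_i$. We cannot expect this to survive a perturbation. Already for $m=k=Q=2$, asking that a form agree with $F$ to first order at two given planes imposes ten linear conditions on six coefficients. Liu avoids this by using the vanishing calibrations of Lawlor \cite{La}, but these need $k\ge3$. There is also no monotonicity formula for a general integrand.

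We argue instead by direct comparison with a union of stationary graphs. We use a second order expansion where the competing current is graphical, and projections onto the planes $P_i$ to control the rest. This way of dividing the estimate appears in Liang's study of Almgren minimal sets near two almost orthogonal planes \cite{Lia}.

Section 2 contains the main estimate. It says that any current with the boundary of a union of convex pieces of the $P_i$ agrees with $Q$ Lipschitz graphs, except for a part of mass at most $C\int d(\vec T)^2d\|T\|$. No minimality is assumed. The estimate plays the role of the transition layer estimate of Ball and James \cite{BJ} for incompatible sets of gradients. Its proof uses truncation by a maximal function, as in \cite{AF,DS}.

In Section 3 we construct the stationary graphs and flatten them by a diffeomorphism. In Section 4 we show that the flattened union has less energy than every other current with the same boundary. Theorem \ref{main} follows in Section 5.

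Theorems \ref{generic} and \ref{nodal} are proved in Section 6. The reason why exposed families are so common is that, for $m,k\ge2$, most $m$-vectors are not simple.

\medskip

\noindent\textbf{Notation}

We refer to \cite{Fe,Si} for currents. $\M$ is the mass, and $\cur\Sigma$ is the current of integration on an oriented submanifold $\Sigma$;

$B(z,r)$ and $\cB(z,r)$ denote open and closed Euclidean balls;

$\Hm$ is the $m$-dimensional Hausdorff measure, and $\alpha$ is the volume of the unit ball of $\R^m$;

$\pi_i$ and $\pi_i^\perp$ are the orthogonal projections onto $P_i$ and $P_i^\perp$;

$\|\cdot\|_{C^j}$ is the supremum of the derivatives of order at most $j$ over the whole domain;

$C$ and $c$ are positive constants that may change from line to line.

\section{Projection properties, and approximation by transverse Lipschitz graphs}

A linear isomorphism of $\R^n$ induces a diffeomorphism of $G$, and multiplies $F-\omega$ by a positive smooth function. So it preserves the conditions of Definition \ref{exposed}. In Sections 2 to 5 we may therefore use coordinates
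\begin{equation}\label{coord}
z=(s,x_1,\dots,x_Q)\in\R^{n-Qk}\times(\R^k)^Q,\qquad P_i=\{x_i=0\}.
\end{equation}
In these coordinates the $\xi_i$ are orthonormal, and each $D_i$ is an open ellipsoid of $P_i$ centered at $0$.

Set $j_i(\xi)=\langle\xi,\xi_i\rangle$. This is the signed Jacobian of $\pi_i$ on the plane $\xi$. We have
\begin{equation}\label{jac}
|j_i(\xi)|\le C|\xi-\xi_l|^2\quad\text{for }\xi\in G\text{ and }l\ne i.
\end{equation}
Indeed, the kernel of $\pi_i$ lies in $P_l$ and has dimension $k\ge2$. So if $\xi$ is the graph of a small linear map $A:P_l\to P_l^\perp$, at least two columns of $\pi_i\circ(I+A)$ are $O(|A|)$.

For an integral current $T$ we define the excess
\begin{equation}
E(T)=\int d(\vec T)^2\,d\|T\|.
\end{equation}

\begin{pro}\label{approx}
For each $i$ let $\Omega_i$ be a bounded convex open subset of $P_i$, oriented by $\xi_i$. Let $T$ be a compactly supported integral current with $\partial T=\sum_i\partial\cur{\Omega_i}$. Then there are disjoint Borel sets $K_i\subset\R^n$, and $1$-Lipschitz maps $u_i:P_i\to P_i^\perp$ that vanish outside $\Omega_i$, with the following properties. If $S_i$ is the oriented graph of $u_i$ over $\Omega_i$, then $T\res K_i=S_i\res K_i$, and
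\begin{equation}\label{approxest}
\|T\|\Big(\R^n\bs\bigcup_iK_i\Big)+\sum_i\|S_i\|(\R^n\bs K_i)+\sum_i\int_{\Omega_i}|\nabla u_i|^2\le C\,E(T),
\end{equation}
where $C$ depends only on $n$.
\end{pro}

The proof needs a lemma that lets us follow a sheet from small scales to large ones. Consider Radon measures $\mu_1,\dots,\mu_Q$ on $\R^n$ such that
\begin{equation}\label{once}
(\pi_i)_\#\mu_i\le\Hm\res P_i\quad\text{for each }i.
\end{equation}
Then $\mu_i(\cB(z,r))\le\alpha r^m$ for every ball. We say that $\cB(z,r)$ is \emph{$i$-heavy} if $\mu_i(\cB(z,r))\ge\frac12\alpha r^m$. Fix $\lambda>1$ such that $(1-\lambda^{-2})^{m/2}>\frac12$. We identify currents of locally finite mass with $m$-vector valued measures.

\begin{lem}\label{scale}
There is $\eta=\eta(n)>0$ with the following property. Let $Z$ be a locally integral $m$-current in $\R^n$ with $\partial Z=0$, let the $\mu_l$ satisfy \eqref{once}, and set $R=Z-\sum_l\xi_l\mu_l$. Suppose that
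\begin{equation}\label{small}
|R|(\cB(z,\rho))\le\eta\rho^m\quad\text{for all }\rho>0,
\end{equation}
and that $\cB(z,r)$ is $i$-heavy. Then

(1) $\cB(z,\lambda r)$ is $i$-heavy;

(2) if $\cB(z',r)$ is $i$-heavy and $|z-z'|\le6r$, then $|\pi_i^\perp(z-z')|\le3r$.
\end{lem}

\begin{proof}
We may take $z=0$, $r=1$ and $i=1$. Suppose that there are counterexamples $Z^j,\mu_l^j$ with $\eta^j\to0$. By \eqref{once} and \eqref{small} their masses are locally bounded. By the compactness theorem for integral currents, a subsequence satisfies $Z^j\to Z$ and $\mu_l^j\to\mu_l$ weakly, where $Z$ is a locally integral cycle, the $\mu_l$ satisfy \eqref{once}, and
\[
Z=\sum_l\xi_l\mu_l .
\]

Let $w_1,\dots,w_m$ be those coordinates in \eqref{coord} that do not belong to the block $x_1$. For $\varphi\in C_c^\infty(\R^n)$ and $1\le b\le m$, consider the form $\beta=\varphi\bigwedge_{b'\ne b}dw_{b'}$. Since $k\ge2$, it contains the differential of at least one coordinate of each block $x_l$, $l\ne1$. Hence $d\beta(\xi_l)=0$ for $l\ne1$, and
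\[
0=Z(d\beta)=\pm\int\frac{\partial\varphi}{\partial w_b}\,d\mu_1 .
\]
So $\mu_1$ is invariant under translations along $P_1$. That is, $\mu_1=(\Hm\res P_1)\times\sigma$ for a measure $\sigma$ on $P_1^\perp$. By \eqref{once}, $\sigma(P_1^\perp)\le1$.

Let $W$ be a unit cube of $P_1$, and $V$ a bounded Borel subset of $P_1^\perp$. As $j_1(\xi_l)=0$ for $l\ne1$,
\[
(\pi_1)_\#\big(Z\res(W\times V)\big)=\sigma(V)\cur W .
\]
The left side has integer multiplicity, so $\sigma(V)\in\{0,1\}$. Thus $\sigma$ is either zero or a unit Dirac mass. But $\mu_1(\cB(0,1))\ge\limsup_j\mu_1^j(\cB(0,1))\ge\frac12\alpha$. Therefore
\[
\mu_1=\Hm\res(P_1+v)\quad\text{for some }v\in P_1^\perp\text{ with }|v|\le1 .
\]

It follows that
\[
\liminf_j\mu_1^j(\cB(0,\lambda))\ge\mu_1(B(0,\lambda))\ge\alpha(\lambda^2-1)^{m/2}>\tfrac12\alpha\lambda^m ,
\]
so (1) holds for $j$ large. Then (2) must fail, at points $z'_j$ that we may assume converge to some $z'$. We get $|\pi_1^\perp z'|\ge3$ and $\mu_1(\cB(z',1))\ge\frac12\alpha$. The second inequality forces $|\pi_1^\perp z'-v|\le1$, and hence $|\pi_1^\perp z'|\le2$, a contradiction.
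\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Write $E=E(T)$ and $\|T\|=\theta\,\Hm\res M$, where $M$ is a rectifiable Borel set and $\theta\ge1$ is integer valued. The sets
\[
M_i=\{z\in M:|\vec T(z)-\xi_i|<\tfrac12\}
\]
are disjoint. On $M_i$ we have $d(\vec T)=|\vec T-\xi_i|$ and $j_i(\vec T)>\frac78$. Outside their union, $d(\vec T)\ge\frac12$. Together with \eqref{jac} this gives
\begin{equation}\label{first}
\|T\|\Big(M\bs\bigcup_lM_l\Big)\le4E\quad\text{and}\quad\int_{M\bs M_i}|j_i(\vec T)|\,d\|T\|\le CE .
\end{equation}

\smallskip
Step 1: most of $M_i$ projects injectively to $P_i$.

Since $(\pi_i)_\#\cur{\Omega_l}=0$ for $l\ne i$, the current $(\pi_i)_\#T-\cur{\Omega_i}$ is a compactly supported $m$-cycle in $P_i$. So it vanishes. For $p\in P_i$ set
\[
N(p)=\sum_{z\in M_i\cap\pi_i^{-1}(p)}\theta(z),\qquad
N'(p)=\sum_{z\in(M\bs M_i)\cap\pi_i^{-1}(p)}\theta(z)\operatorname{sign}j_i(\vec T(z)).
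\]
By the area formula and \eqref{first}, these are finite integers almost everywhere, and
\[
N+N'=\mathbf 1_{\Omega_i}\ \text{ a.e.},\qquad\int_{P_i}|N'|\le CE .
\]
Let $A_i$ be a Borel subset of full measure of $\{p\in\Omega_i:N(p)=1\}$, and put $X_i=M_i\cap\pi_i^{-1}(A_i)$. Then $\theta=1$ on $X_i$, and $\pi_i$ maps $X_i$ bijectively onto $A_i$.

Almost everywhere on $\Omega_i\bs A_i$ we have $|N'|=|N-1|\ge1$. Almost everywhere outside $\Omega_i$ we have $N=|N'|$. In both cases $N\le2|N'|$. Consequently
\begin{equation}\label{second}
\Hm(\Omega_i\bs A_i)\le CE\quad\text{and}\quad\|T\|(M_i\bs X_i)\le\tfrac87\int_{P_i\bs A_i}N\le CE .
\end{equation}
Set $X_0=M\bs\bigcup_{i\ge1}X_i$, and define the measure
\[
e=d(\vec T)^2\|T\|+\|T\|\res X_0 .
\]
By \eqref{first} and \eqref{second}, $e(\R^n)\le CE$.

\smallskip
Step 2: the good sets $K_i$.

We complete $T$ to the cycle $Z=T+\sum_i\cur{P_i\bs\Omega_i}$, and we set
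\[
\mu_i=j_i(\vec T)\,\Hm\res X_i+\Hm\res(P_i\bs\Omega_i).
\]
Then $(\pi_i)_\#\mu_i=\Hm\res(A_i\cup(P_i\bs\Omega_i))$, so \eqref{once} holds. The remainder is
\[
R=Z-\sum_i\xi_i\mu_i=\vec T\,\|T\|\res X_0+\sum_i\big(\vec T-j_i(\vec T)\xi_i\big)\|T\|\res X_i .
\]
On $X_i$ we have $|\vec T-j_i(\vec T)\xi_i|\le|\vec T-\xi_i|=d(\vec T)$, and $\|T\|\res X_i\le\frac87\mu_i$. By the Cauchy--Schwarz inequality, every ball $\cB$ of radius $\rho$ satisfies
\[
|R|(\cB)\le e(\cB)+C\big(\rho^me(\cB)\big)^{1/2}.
\]
So there is $\eta'=\eta'(n)>0$ such that \eqref{small} holds at each point $z$ for which
\begin{equation}\label{max}
e(\cB(z,\rho))\le\eta'\rho^m\quad\text{for all }\rho>0 .
\end{equation}

Let $K_i$ be the set of points $z\in X_i$ that satisfy \eqref{max} and
\begin{equation}\label{dens}
\liminf_{r\to0}\frac{\mu_i(\cB(z,r))}{\alpha r^m}>\frac12 .
\end{equation}
Since $X_i$ is rectifiable and $j_i(\vec T)>\frac78$ on it, \eqref{dens} holds at $\Hm$-almost every point of $X_i$. By the Vitali covering lemma, the set where \eqref{max} fails is covered by balls $\cB(z_b,5\rho_b)$, where the $\cB(z_b,\rho_b)$ are disjoint and $e(\cB(z_b,\rho_b))>\eta'\rho_b^m$. Hence
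\[
\mu_i(X_i\bs K_i)\le\sum_b\alpha(5\rho_b)^m\le C\,e(\R^n)\le CE .
\]
Combining this with \eqref{first} and \eqref{second}, we obtain
\begin{equation}\label{third}
\|T\|\Big(\R^n\bs\bigcup_iK_i\Big)\le CE\quad\text{and}\quad\Hm(\Omega_i\bs\pi_i(K_i))\le CE .
\end{equation}

\smallskip
Step 3: $K_i\cup(P_i\bs\Omega_i)$ is a Lipschitz graph.

Let $z\in K_i$. All small balls centered at $z$ are $i$-heavy, by \eqref{dens}. Applying (1) of Lemma \ref{scale} repeatedly, we see that all balls centered at $z$ are $i$-heavy. All balls centered at a point of $P_i\bs\Omega_i$ are $i$-heavy as well, because by convexity $P_i\bs\Omega_i$ contains a half space of $P_i$ whose boundary passes through that point.

Now take $z\in K_i$ and $z'\in K_i\cup(P_i\bs\Omega_i)$ with $z'\ne z$. We apply (2) of Lemma \ref{scale} with $r=|z-z'|/6$, and get $|\pi_i^\perp(z-z')|\le\frac12|z-z'|$. Therefore
\[
|\pi_i^\perp(z-z')|\le|\pi_i(z-z')| .
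\]
This inequality is trivial when both points lie in $P_i$. So $K_i\cup(P_i\bs\Omega_i)$ is the graph of a $1$-Lipschitz map on a subset of $P_i$. By Kirszbraun's theorem it extends to a $1$-Lipschitz map $u_i:P_i\to P_i^\perp$, which vanishes outside $\Omega_i$.

At almost every point of $K_i$, the currents $T$ and $S_i$ have the same tangent plane and multiplicity one, and $j_i$ is positive on both orientations. Thus $T\res K_i=S_i\res K_i$, and $|\nabla u_i(\pi_iz)|\le C\,d(\vec T(z))$ for almost every $z\in K_i$. The rest of the graph has bounded slope and lies above $\Omega_i\bs\pi_i(K_i)$. So \eqref{approxest} follows from \eqref{third}.
\end{proof}

\section{Existence and flattening of stationary graphs}

From now until the end of Section 5, $F$ is as in Theorem \ref{main}. For a function $H$ on $\R^n\times G$, extended by homogeneity, we set
\begin{equation}
L_i^H(p,v,A)=H\big(p+v,\textstyle\bigwedge_m(I+A)\,\xi_i\big)
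\end{equation}
for $p\in P_i$, $v\in P_i^\perp$ and $A:P_i\to P_i^\perp$ linear. By the area formula, the value of $H$ on the graph of a Lipschitz map $f:\Omega\subset P_i\to P_i^\perp$ is $\int_\Omega L_i^H(p,f,\nabla f)$. We say that $f$ is $H$-stationary on $\Omega$ if
\begin{equation}\label{stat}
\int_\Omega\partial_vL_i^H(p,f,\nabla f)\cdot\varphi+\partial_AL_i^H(p,f,\nabla f)\cdot\nabla\varphi=0
\end{equation}
for all $\varphi\in C_c^\infty(\Omega,P_i^\perp)$.

If $\Phi$ is a diffeomorphism of $\R^n$, we define the integrand $\Phi_*H$ by
\[
(\Phi_*H)\big(\Phi(z),\textstyle\bigwedge_mD\Phi(z)\,\xi\big)=H(z,\xi).
\]
Then $(\Phi_*H)(\Phi_\#T)=H(T)$ for all $T$. Since $F$ is smooth and does not depend on $z$, the chain rule gives
\begin{equation}\label{push}
\|\Phi_*H-F\|_{C^j}\le C\big(\|H-F\|_{C^j}+\|\Phi-\mathrm{id}\|_{C^{j+1}}\big)
\end{equation}
when the right side is small, with $C$ depending on $F$ and $j$.

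\begin{pro}\label{flat}
For each $\e>0$ there is $\delta_1>0$ such that, for each integrand $H$ with $\|H-F\|_{C^6}\le\delta_1$, we can find a smooth diffeomorphism $\Phi$ of $\R^n$ and convex open sets $\Omega_i\subset P_i$ such that

(1) $0\in\Omega_i\subset(1+\e)D_i$, and $\Phi_\#\cur\Gamma=\sum_i\partial\cur{\Omega_i}$;

(2) $\|\Phi-\mathrm{id}\|_{C^3}\le\e$ and $\|\Phi_*H-F\|_{C^2}\le\e$;

(3) the zero map is $\Phi_*H$-stationary on each $\Omega_i$.
\end{pro}

\begin{proof}
Fix $i$. Let $Y$ be the space of maps $f\in C^{3,1/2}(\overline D_i,P_i^\perp)$ that vanish on $\partial D_i$. The Euler--Lagrange operator
\[
\mathcal E(H,f)=\operatorname{div}\big(\partial_AL_i^H(\cdot,f,\nabla f)\big)-\partial_vL_i^H(\cdot,f,\nabla f)
\]
is a $C^1$ map from $C^6(\R^n\times G)\times Y$ to $C^{1,1/2}(\overline D_i,P_i^\perp)$. As $L_i^F$ depends only on $A$, we have $\mathcal E(F,0)=0$.

The function $L_i^\omega$ is an affine combination of the minors of $A$, so it is a null Lagrangian, and $\mathcal E(F,\cdot)=\mathcal E(F-\omega,\cdot)$. By \eqref{gap}, $L_i^{F-\omega}$ vanishes at $A=0$ and is at least $c|A|^2$ nearby. So its Hessian $\mathcal A$ at $0$ is positive definite. The derivative of $\mathcal E(F,\cdot)$ at $0$ is $f\mapsto\operatorname{div}(\mathcal A\nabla f)$. By the Lax--Milgram theorem and the Schauder theory for strongly elliptic systems (\cite{Mo}, Chapter 6), it is an isomorphism from $Y$ onto $C^{1,1/2}$.

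The implicit function theorem now gives, for $\delta_1$ small, an $H$-stationary map $f_i\in Y$ with $\|f_i\|_{C^{3,1/2}}\le C\delta_1$. By elliptic regularity $f_i$ is smooth on $\overline D_i$. We extend it to a smooth compactly supported map on $P_i$, with $\|f_i\|_{C^3}\le C\delta_1$, and set
\begin{equation}
\Phi(z)=z-\sum_lf_l(\pi_lz).
\end{equation}
Then $\|\Phi-\mathrm{id}\|_{C^3}\le C\delta_1$. For $\delta_1$ small, $\Phi$ is a diffeomorphism, and (2) follows from \eqref{push}.

For $l\ne i$, the map $f_l$ takes its values in $P_l^\perp\subset P_i$. So for $p\in P_i$ the point
\[
\phi_i(p)=\Phi(p+f_i(p))=p-\sum_{l\ne i}f_l\big(\pi_l(p+f_i(p))\big)
\]
lies in $P_i$, and $\phi_i$ is a diffeomorphism of $P_i$ that is $C^3$ close to the identity. Put $\Omega_i=\phi_i(D_i)$. Since $\partial D_i$ has positive curvature, so does $\partial\Omega_i$ when $\delta_1$ is small, and $\Omega_i$ is convex. As $f_i=0$ on $\partial D_i$, we get (1).

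Finally let $\varphi\in C_c^\infty(\Omega_i,P_i^\perp)$. For $t$ small, the image under $\Phi^{-1}$ of the graph of $t\varphi$ is the graph over $D_i$ of a map $f_i^t$. This map depends smoothly on $t$, and equals $f_i$ for $t=0$ and outside a fixed compact subset of $D_i$. Since $f_i$ is $H$-stationary, the $H$-energy of this graph has zero derivative at $t=0$. This is (3).
\end{proof}

\section{Estimates for competitors of a union of stationary discs}

We now compare the flat configuration with an arbitrary current. The form $\omega$ gives a gain $aE(T)$ for $F$, and Proposition \ref{approx} shows that a small perturbation of $F$ can take back only a small part of it.

\begin{pro}\label{compare}
There is $\e_0>0$, depending only on $F$ and the $D_i$, with the following property. Let $H$ be an integrand with $\|H-F\|_{C^2}\le\e_0$. Let $\Omega_i\subset2D_i$ be convex open subsets of the $P_i$ on which the zero map is $H$-stationary, and set $T_0=\sum_i\cur{\Omega_i}$. Then every compactly supported integral current $T$ with $\partial T=\partial T_0$ satisfies
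\begin{equation}\label{coercive}
H(T)\ge H(T_0)+\frac a2\,E(T).
\end{equation}
Moreover, $T_0$ is the only $H$-minimizing current with boundary $\partial T_0$.
\end{pro}

\begin{proof}
The form $\omega$ is exact, so $T(\omega)=T_0(\omega)=F(T_0)$. By \eqref{gap},
\begin{equation}\label{gain}
F(T)-F(T_0)=\int(F-\omega)(\vec T)\,d\|T\|\ge aE(T).
\end{equation}

Set $h=H-F$, and let $K_i$, $u_i$, $S_i$ be given by Proposition \ref{approx}. Since $T$ and $S_i$ agree on $K_i$ and $|h|\le\e_0$, \eqref{approxest} gives
\begin{equation}\label{loss1}
\Big|h(T)-\sum_ih(S_i)\Big|\le C\e_0E(T).
\end{equation}

The second derivatives of $L_i^h$ in $(v,A)$ are bounded by $C\e_0$ on the set where $A$ has operator norm at most $1$. By Taylor's formula,
\[
\big|h(S_i)-h(\cur{\Omega_i})-\ell_i\big|\le C\e_0\int_{\Omega_i}|u_i|^2+|\nabla u_i|^2,
\]
where
\[
\ell_i=\int_{\Omega_i}\partial_vL_i^h(p,0,0)\cdot u_i+\partial_AL_i^h(p,0,0)\cdot\nabla u_i .
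\]
The zero map is stationary for $H$ by hypothesis, and for $F$ because $L_i^F$ depends only on $A$. The map $u_i$ is Lipschitz and vanishes outside $\Omega_i$, so it belongs to $W_0^{1,2}(\Omega_i)$ and can be used as a test function in \eqref{stat}. Hence $\ell_i=0$. By Poincar\'e's inequality on $2D_i$ and \eqref{approxest},
\begin{equation}\label{loss2}
\Big|\sum_ih(S_i)-h(T_0)\Big|\le C\e_0\sum_i\int_{\Omega_i}|\nabla u_i|^2\le C\e_0E(T).
\end{equation}

Adding \eqref{gain}, \eqref{loss1} and \eqref{loss2}, we find $H(T)-H(T_0)\ge(a-C\e_0)E(T)$. This is \eqref{coercive} when $\e_0$ is small.

In particular $T_0$ is $H$-minimizing, and any other minimizer $T$ has $E(T)=0$. Then \eqref{approxest} shows that $T=\sum_iS_i$ and that every $u_i$ vanishes. So $T=T_0$.
\end{proof}

\section{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\e\le\min(\e_0,1)$ small, and let $\delta_1$ be given by Proposition \ref{flat}. Since $\Gamma$ is a compact embedded submanifold, $\gamma-\mathrm{id}$ extends to a smooth compactly supported map on $\R^n$ whose $C^7$ norm is at most $C\delta$. So for $\delta$ small, $\gamma$ extends to a diffeomorphism $\Xi$ of $\R^n$. By \eqref{push}, the integrand $H'=(\Xi^{-1})_*H$ satisfies $\|H'-F\|_{C^6}\le C\delta\le\delta_1$.

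Apply Proposition \ref{flat} to $H'$. We get $\Phi$ and the $\Omega_i$, and we set $\Psi=\Phi\circ\Xi^{-1}$ and $T_0=\sum_i\cur{\Omega_i}$. The map $T\mapsto\Psi_\#T$ is a bijection from the currents bounded by $\gamma_\#\cur\Gamma$ onto those bounded by $\partial T_0$, and $H(T)=(\Phi_*H')(\Psi_\#T)$. The integrand $\Phi_*H'$ satisfies the hypotheses of Proposition \ref{compare}. So the unique $H$-minimizing current with boundary $\gamma_\#\cur\Gamma$ is
\[
\sum_i\cur{\Sigma_i},\qquad\Sigma_i=\Psi^{-1}(\Omega_i).
\]
When $\e$ and $\delta$ are small, each $\Sigma_i$ lies as near $D_i$ as we wish. In the original coordinates it is then contained in $B(0,Q+1)$.

The singular points are the points of $\bigcup_{i\ne l}\Sigma_i\cap\Sigma_l$ that do not lie on $\gamma(\Gamma)$. Each $\Omega_i\cap\Omega_l$ is a neighborhood of $0$ in $P_i\cap P_l$, which has dimension $m-k$. Finally $\Psi^{-1}(0)$ is an interior point of all the $\Sigma_i$.
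\end{proof}

\section{Persistent singularities for generic integrands and for nodal curves}

We return to an arbitrary constant integrand $F$, and to the original Euclidean structure. We first find a form that touches $F$ from below at many planes.

\begin{lem}\label{contact}
Let $F$ be a constant integrand, and let $Qk\le n$. There are a constant $m$-form $\omega$ with $\omega\le F$ on $G$, and $\xi_1,\dots,\xi_Q\in G$ spanning distinct planes, such that $\omega(\xi_i)=F(\xi_i)$ for all $i$.
\end{lem}

\begin{proof}
Take $Qk$ orthonormal vectors $e_{i,b}$, $1\le i\le Q$, $1\le b\le k$. Let $\tau$ be the $m$-vector whose Hodge dual is
\[
*\tau=\sum_{i=1}^Qe_{i,1}\wedge\dots\wedge e_{i,k}.
\]
We claim that $\tau$ is not a sum of fewer than $Q$ simple $m$-vectors. If it is a sum of $q$ of them, then $*\tau\in\bigwedge_kW$ for a subspace $W$ of dimension at most $qk$. All contractions of $*\tau$ with $(k-1)$-covectors then lie in $W$. Since $k\ge2$, each $e_{i,b}$ is such a contraction. So $q\ge Q$.

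Let $\mathcal K\subset\bigwedge_m\R^n$ be the convex hull of the compact set $\{\xi/F(\xi):\xi\in G\}$. It is compact, and $0$ is an interior point. Choose $t>0$ with $t\tau\in\partial\mathcal K$, and a linear form $\omega$ such that $\omega\le1$ on $\mathcal K$ and $\omega(t\tau)=1$. Then $\omega\le F$ on $G$. Write $t\tau$ as a finite convex combination, with positive weights, of distinct points $\xi/F(\xi)$. Each of these satisfies $\omega(\xi)=F(\xi)$, and by the claim there are at least $Q$ of them. No two are opposite, because $\omega$ is positive on all of them.
\end{proof}

Next we make this family exposed and transverse, by perturbations that preserve all the classes in Theorem \ref{generic}. For a smooth even function $\psi$ on the unit sphere of $\R^n$, let $\overline\psi(\xi)$ be its mean value on the unit sphere of the plane $\xi$. For $\psi$ small we define $F_\psi$ by
\begin{equation}
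\frac1{F_\psi}=\frac1F+\overline\psi .
\end{equation}
If $F$ is even or elliptic, then so is $F_\psi$ for $\psi$ small. If $F$ is the Busemann--Hausdorff integrand of a smooth norm whose unit ball has radial function $\varrho$, then $1/F=\overline{\varrho^m}$. In this case $F_\psi$ comes from the radial function $(\varrho^m+\psi)^{1/m}$, which still defines a smooth norm when $\psi$ is small.

\begin{lem}\label{dense}
Let $F$ be a constant integrand, and let $Q\ge2$ with $Qk\le n$. There are functions $\psi$, arbitrarily small in $C^\infty$, such that $F_\psi$ has an exposed transverse family of $Q$ planes.
\end{lem}

\begin{proof}
Take $\omega$ and the $\xi_i$ from Lemma \ref{contact}, and let $P_i$ be their planes. Set
\[
g(v)=\prod_l\operatorname{dist}(v,P_l)^2,\qquad g_i(v)=\prod_{l\ne i}\operatorname{dist}(v,P_l)^2 .
\]
The planes are distinct, so $g_i>0$ almost everywhere on the unit sphere of $P_i$. Hence the formula
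\[
\langle A,B\rangle_i=\text{the mean value of }g_i(v)\langle Av,Bv\rangle\text{ on the unit sphere of }P_i
\]
defines a scalar product on the linear maps $P_i\to P_i^\perp$. We use these maps as a chart of $G$ near $\xi_i$. The unit sphere of the graph of $A$ is the isometric image of that of $P_i$ under
\begin{equation}\label{param}
v\mapsto(I+A)(I+A^*A)^{-1/2}v=v+Av+O(|A|^2).
\end{equation}

\smallskip
Step 1: we make the family exposed.

By \eqref{param}, $\overline g=\langle A,A\rangle_i+O(|A|^3)$ near $\xi_i$. Also $\overline g(\xi)=0$ only if the plane $\xi$ lies in $\bigcup_lP_l$, that is, only if $\xi=\pm\xi_l$ for some $l$. Fix a small $t>0$, and set $F'=F_{-tg}$. Then
\[
F'-\omega=(F-\omega)+tFF'\,\overline g .
\]
Both terms are nonnegative, and the first is positive at $-\xi_l$. So $F'-\omega$ vanishes only at $\xi_1,\dots,\xi_Q$, and its Hessian at these points is positive definite.

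\smallskip
Step 2: we move the planes.

Let $\mathcal X$ be the finite dimensional space spanned by the even functions
\[
\psi_{i,b,B}(v)=g_i(v)\big(b+\langle B\pi_iv,\pi_i^\perp v\rangle\big),
\]
where $b\in\R$ and $B:P_i\to P_i^\perp$ is linear. For $l\ne i$ this function vanishes to second order on $P_l$, so the value and the differential of $\overline\psi_{i,b,B}$ vanish at $\xi_l$. Its value at $\xi_i$ is $b\,\overline g_i(\xi_i)$, and $\overline g_i(\xi_i)>0$. When $b=0$, its differential at $\xi_i$ is $A\mapsto\langle A,B\rangle_i$, by \eqref{param}. Therefore the linear map that sends $\psi\in\mathcal X$ to the $1$-jets of $\overline\psi$ at $\xi_1,\dots,\xi_Q$ is onto. By continuity, the same holds at all nearby $Q$-tuples $(\xi_1',\dots,\xi_Q')$, with uniformly bounded right inverses.

Since $Qk\le n$, transverse families are dense in $G^Q$. Let $(\xi_i')$ be one that is near $(\xi_i)$. The function $1/\omega-1/F'$ is smooth near each $\xi_i$, and its $1$-jet vanishes there. So we can choose $\psi'\in\mathcal X$ such that $\overline{\psi'}$ has the same $1$-jet as $1/\omega-1/F'$ at each $\xi_i'$, and $\psi'\to0$ as $(\xi_i')\to(\xi_i)$.

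Set $F''=F_{\psi'-tg}$, so that $1/F''=1/F'+\overline{\psi'}$. Then $F''-\omega$ and its differential vanish at each $\xi_i'$. When $(\xi'_i)$ is near enough to $(\xi_i)$, the function $F''-\omega$ is $C^2$ close to $F'-\omega$. It is then uniformly convex on fixed coordinate balls around the $\xi_i$, which contain the $\xi_i'$, and bounded below by a positive constant outside them. Hence $(\xi_i')$ is exposed for $F''$. The function $\psi=\psi'-tg$ is as small as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Since $k\le m$, we have $Q=\lfloor n/k\rfloor\ge2$. Let $\mathcal U$ be the set of $F\in\mathcal F$ for which the conclusion of Theorem \ref{main} holds, for some transverse family of $Q$ planes and some $\delta>0$. If it holds for $F$ and $\delta$, then it holds, with the same planes and $\delta/2$, for every $F_1$ such that $\|F_1-F\|_{C^6}<\delta/2$. So $\mathcal U$ is open. It is dense by Lemma \ref{dense} and Theorem \ref{main}.
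\end{proof}

For the last theorem we use the following form of Almgren's regularity theorem (\cite{Al}; see also \cite{Fe}, 5.3.14, and \cite{SS}). Suppose that integrands $H_j$ converge smoothly to an elliptic integrand. Suppose that, in some open set, locally $H_j$-minimizing currents without boundary converge weakly, together with their mass measures, to a smooth submanifold of multiplicity one. Then on compact subsets they are smooth submanifolds of multiplicity one for $j$ large, and the convergence is smooth.

\begin{proof}[Proof of Theorem \ref{nodal}]
An integrand on $N$ is a positive smooth function on the bundle $G(N)$ of oriented tangent $2$-planes. The tangent planes of $\Sigma$, with two of them at each double point, form a compact embedded surface $\widehat\Sigma\subset G(N)$. Take a smooth function $q\ge0$ on $G(N)$ that is comparable to the squared distance to $\widehat\Sigma$. Set $F=1+tq$, with $t>0$ so small that $F$ is elliptic. We will show that all integrands near $F$ have the required property. We can then take for $\mathcal V$ the union of these neighborhoods over all small $t$.

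If $T$ is an integral cycle homologous to $\cur\Sigma$, Wirtinger's inequality gives
\begin{equation}\label{wirt}
F(T)\ge\M(T)\ge\M(\cur\Sigma)=F(\cur\Sigma).
\end{equation}
If equality holds, then $q(z,\vec T)=0$ almost everywhere, so $\operatorname{spt}T\subset\Sigma$. The regular part of $\Sigma$ is connected, so by the constancy theorem $T$ is a multiple of $\cur\Sigma$. Integrating the K\"ahler form, we get $T=\cur\Sigma$. Thus $\cur\Sigma$ is the only minimizer of $F$ in its class.

Now let $H_j\to F$ smoothly, and let $T_j$ minimize $H_j$ in this class. It is enough to prove the conclusion for $j$ large. From $H_j(T_j)\le H_j(\cur\Sigma)$ and \eqref{wirt}, both $F(T_j)$ and $\M(T_j)$ tend to $\M(\cur\Sigma)$. By compactness, lower semicontinuity of $F$ and uniqueness, $T_j\to\cur\Sigma$, and hence $\|T_j\|\to\|\cur\Sigma\|$. By the regularity theorem the convergence is smooth away from the double points.

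Near a double point, choose holomorphic coordinates in which $\Sigma=\{x_1x_2=0\}$, and let $F_0=F(0,\cdot)$. Near the fiber over $0$, the surface $\widehat\Sigma$ consists of two smooth sections, one over each axis. So $q(0,\xi)\ge c\,d(\xi)^2$, where $d$ is the distance to the two oriented axes. With Wirtinger's inequality, this shows that the axes form an exposed transverse family for $F_0$, the form $\omega$ being the K\"ahler form at $0$. Let $\delta$ be given by Theorem \ref{main} for $F_0$.

We dilate the coordinates by a large fixed factor, and renormalize the integrands by the corresponding constant. Then $F$ is as near $F_0$ in $C^6$ on $B(0,10)$ as we wish. Let $\chi$ be a fixed cut-off function with support in $B(0,10)$, equal to $1$ on $B(0,5)$. For $j$ large, the integrand $H_j'=F_0+\chi(H_j-F_0)$ on $\R^4$ satisfies $\|H_j'-F_0\|_{C^6}\le\delta$.

Set $U=\{|x_1|<2,\ |x_2|<1\}$. Then $\Sigma\cap U=D_1\cup D_2$, and $\Sigma$ meets $\partial U$ transversally, at smooth points of $\partial U$. By smooth convergence near $\partial U$,
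\[
\partial(T_j\res U)=(\gamma_j)_\#\cur\Gamma,\qquad\text{with }\gamma_j\to\mathrm{id}\text{ smoothly}.
\]
For $j$ large, Theorem \ref{main} gives a unique $H_j'$-minimizing current $T_j'$ with this boundary. It lies in $B(0,3)$, and consists of two smooth discs that cross transversally at exactly one point. Replacing $T_j\res U$ with $T_j'$ does not change the homology class of $T_j$. Since $H_j'=H_j$ on $B(0,5)$, the minimality of $T_j$ yields $H_j'(T_j\res U)\le H_j'(T_j')$. By uniqueness, $T_j\res U=T_j'$.

This holds at each of the $\nu$ double points, and $T_j$ is smooth and embedded elsewhere.
\end{proof}

\end{document}
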